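\documentclass[a4paper,10pt]{article}

\usepackage[english]{babel}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[breaklinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{question}{Question}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{thmD}{Theorem D}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\td}{\,\mathrm{d}}
\newcommand{\dm}[1]{\frac{\mathrm{d}#1}{#1}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}
\numberwithin{equation}{section}

\title{The sharp Hardy--Littlewood--Sobolev inequality\\ in split signature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We determine the best constant and all extremal functions in the Hardy--Littlewood--Sobolev inequality for the Riesz distribution $|Q|^{-\lambda}$ of a quadratic form $Q$ of signature $(m,m)$. The result holds for every $m\geq2$ and in the whole range $0<\lambda<m$, although the kernel is locally integrable only for $\lambda<1$. Equivalently, the normalized Knapp--Stein operators of $O(m+1,m+1)$ on $\Sph^m\times\Sph^m$ are contractions from $L^p$ to $L^{p'}$ for all $1<p<2$.

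This gives sharp Sobolev inequalities for the complementary series and for the minimal representation. We also prove that the latter inequality holds, with the same constant, for the ultrahyperbolic equation on the tangent bundle of every complete simply connected manifold without conjugate points.
\end{abstract}

\tableofcontents

\section{Introduction}

A unitary representation that is realized in a space of functions often carries two invariant norms, its Hilbert norm and an $L^p$-norm. Comparing them exactly leads to some of the basic inequalities of analysis. Lieb's sharp Hardy--Littlewood--Sobolev inequality \cite{Lie83} does this for the complementary series of $O(n+1,1)$, and the theorem of Frank and Lieb \cite{FL12} does it for $SU(n+1,1)$. These groups have real rank one, and the integral kernels are positive. In this article we solve the corresponding problem for $O(m+1,m+1)$, $m\geq2$, the conformal group of the indefinite quadratic form
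\begin{equation*}
 Q(z)=x\cdot y,\qquad z=(x,y)\in\R^m\times\R^m.
\end{equation*}

For $0<\lambda<1$ and $F_1,F_2\in C_c^\infty(\R^{2m})$ put
\begin{equation}
 I_\lambda(F_1,F_2):=\frac{1}{\Gamma(\frac{1-\lambda}{2})}\iint\frac{F_1(z_1)\overline{F_2(z_2)}}{|Q(z_1-z_2)|^{\lambda}}\td z_1\td z_2.\label{eq:DefI}
\end{equation}
This form continues analytically to $0<\lambda<m$ (see Lemma \ref{lem:PartialFT}). At $\lambda=1$ its kernel is the measure $\delta(Q)$ on the isotropic cone, and for $\lambda>1$ it is a distribution which is singular along the whole cone. By scaling, $I_\lambda$ can be bounded on $L^p\times L^p$ only for $p=\frac{2m}{2m-\lambda}$.

\begin{question}
What is the norm of $I_\lambda$, and which functions attain it?
\end{question}

The answer involves the quartic polynomial
\begin{equation*}
 W(x,y):=1+|x|^2+|y|^2+(x\cdot y)^2,\qquad
 V:=\int_{\R^{2m}}W^{-m}\td z=\frac{\pi^{m+\frac12}\,\Gamma(\frac m2)}{\Gamma(m)\Gamma(\frac{m+1}{2})}.
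\end{equation*}
By a \textit{similarity} we mean an affine map of $\R^{2m}$ whose linear part multiplies $Q$ by a non-zero constant. Our main result is proved in Section \ref{sec:Main}:

\begin{thmA}[Sharp Hardy--Littlewood--Sobolev inequality]
Let $m\geq2$, $0<\lambda<m$ and $p=\frac{2m}{2m-\lambda}$. Then $I_\lambda$ extends to complex-valued functions in $L^p(\R^{2m})$, and
\begin{equation*}
 |I_\lambda(F_1,F_2)|\leq C_{m,\lambda}\|F_1\|_p\|F_2\|_p,\qquad
 C_{m,\lambda}:=\frac{\pi^m\,\Gamma(\frac{m-\lambda}{2})}{\Gamma(m-\frac\lambda2)\,\Gamma(\frac{m-\lambda+1}{2})}\,V^{\frac\lambda m-1}.
\end{equation*}
For non-zero $F_1,F_2$, equality holds if and only if there is a similarity $\gamma$ such that both are constant multiples of $(W\circ\gamma)^{-m/p}$.
\end{thmA}

From now on we use the parameters
\begin{equation}
 s=m-\lambda,\qquad p=\frac{2m}{m+s},\qquad r=p'=\frac{2m}{m-s},\qquad\theta=\frac sm=\frac1p-\frac1r.\label{eq:Param}
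\end{equation}
Let $X=\Sph^m\times\Sph^m$ with its invariant probability measure. An even function on $X$ has an expansion $u=\sum u_{a,b}$ into spherical harmonics of bidegree $(a,b)$ with $a+b$ even. The Knapp--Stein operator $\mathcal A_s$ of the group $G=O(m+1,m+1)$, normalized by $\mathcal A_s1=1$, multiplies $u_{a,b}$ by
\begin{equation}
 e_{a,b}(s):=\frac{(\frac{m-s}{2})_j}{(\frac{m+s}{2})_j}\cdot\frac{(\frac{1-s}{2})_k}{(\frac{1+s}{2})_k},\qquad j=\frac{a+b}{2},\quad k=\frac{|a-b|}{2}.\label{eq:EigVal}
\end{equation}
For $s>1$ these numbers take both signs. In the compact picture Theorem A reads as follows (see Section \ref{sec:RepTh}):

\begin{thmB}[Knapp--Stein operators]
For $0<s<m$ and all even $\phi\in L^p(X)$ we have $\|\mathcal A_s\phi\|_r\leq\|\phi\|_p$. Equality holds precisely on the $G$-orbits of the constant functions.
\end{thmB}

For $0<s<1$ the operator $\mathcal A_s$ is positive and defines the complementary series. At $s=1$ only the terms with $a=b$ survive, and the image is the minimal representation of $G$, realized on solutions of the Yamabe equation on $X$ (see \cite{KO03a}). This part of the range gives:

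\begin{thmC}[Sobolev inequalities]
Let $0<s\leq1$ and let $u$ be an even function on $X$, with $u_{a,b}=0$ for $a\neq b$ if $s=1$. Then
\begin{equation*}
 \|u\|_r^2\leq\sum e_{a,b}(s)^{-1}\|u_{a,b}\|_2^2.
\end{equation*}
Both sides are $G$-invariant, and equality holds for $u=1$.
\end{thmC}

We also obtain a sharp logarithmic Sobolev inequality, and sharp inequalities for the groups $U(n,n)$ and $Sp(n,n)$ (see Corollaries \ref{cor:LogSob} and \ref{cor:Unitary}).

The Yamabe equation makes sense on any pseudo-Riemannian manifold, and the inequality for $s=1$ extends to a large class of curved ones. Let $M$ be an $m$-dimensional Riemannian manifold. Pairing horizontal with vertical vectors gives $TM$ a metric of signature $(m,m)$, the Riemann extension of Patterson and Walker \cite{PW52}. Its Yamabe operator is a multiple of $\square=\sum X_i\,\partial/\partial y_i$, where the $X_i$ are the horizontal lifts of an orthonormal frame and the $y_i$ are the corresponding fibre coordinates. If a function $\psi$ on $TM$ is invariant under the geodesic flow, then
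\begin{equation}
 u(x,y)=\int_{T_xM}e^{i\,y\cdot\eta}\,\psi(x,\eta)\td\eta\label{eq:Solution}
\end{equation}
solves $\square u=0$. Let $\td\ell$ be the Liouville measure on the set of unoriented geodesics, normalized as in \eqref{eq:Santalo}. Section \ref{sec:Curved} contains the proof of:

\begin{thmD}[Curved ultrahyperbolic equations]
Suppose $M$ is complete, simply connected and without conjugate points. Then for every invariant $\psi$ which is bounded and vanishes for large $|\eta|$,
\begin{equation*}
 \|u\|_{L^{\frac{2m}{m-1}}(TM)}^2\leq\frac{2^m\pi^{m+1}}{(m-1)V^{1/m}}\int\!\!\int_\R|\psi(k\dot\ell)|^2|k|^m\td k\td\ell.
\end{equation*}
For $M=\R^m$ the constant is best possible.
\end{thmD}

No bound on the curvature of $M$ is needed here.\\

The proof of Theorem A uses the foliation of $\R^{2m}$ by the null planes $x=\mathrm{const}$. It splits the problem into two sharp inequalities, matching the two factors in \eqref{eq:EigVal}. The first is an affinely invariant inequality of Hausdorff--Young type on each null plane (Theorem \ref{thm:Fibre}). The second is an inequality for four functions on each line of the base (Theorem \ref{thm:Line}). In both cases we compare an analytic family of integrals with its Poisson integral over the imaginary axis, where Plancherel's theorem applies. The difference is controlled by Beckner's theorem \cite{Bec75} in the first case and by a positive kernel in the second.

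Our starting point was the work of Hilgert, Kobayashi, Mano and M\"ollers \cite{HKMM11}. Their eigenfunctions $\Lambda_{2,j}^{\mu,\nu}\in L^2(\R_+,x^{\mu+\nu+1}\td x)$ of a fourth order operator give, for integral parameters, $K$-finite vectors in the $L^2$-model of the minimal representation \cite{KO03b,KM11}. In that model the extremal vector of Theorem C for $s=1$ is $\Lambda_{2,0}^{m-2,m-2}$. Non-integral parameters occur as well: the $K$-Bessel function $\Lambda_{2,0}^{m-2,s}$ is the dual extremal function in Theorem \ref{thm:Fibre}, and our condition $s<m$ is their condition $\mu-\nu>-2$ for square integrability.

Without best constants, the flat inequalities follow by Stein's complex interpolation, as in Strichartz's treatment of the case $s=1$ in \cite{Str77}. For sharp inequalities of Knapp--Stein operators in rank one we refer to \cite{Bec93,CLZ14,FL12,Lie83} and to the surveys \cite{Ors12,Ors26}. The only instance of Theorem A that we know in the literature is $(m,\lambda)=(2,1)$. By John's description of ultrahyperbolic solutions \cite{Joh38}, it amounts to the sharp $L^2\to L^4$ inequality for the X-ray transform in $\R^3$, due to Drouot \cite{Dro14} and, for uniqueness, Flock \cite{Flo16}. When $r$ is an even integer, the inequality in Theorem \ref{thm:Fibre} follows from \cite{Lie83} and the Fourier rearrangement of Lenzmann and Sok \cite{LS21}. The case $s=1$ of Theorem \ref{thm:Line} is the reversed inequality of Dou and Zhu \cite{DZ15} on the line. The change of variables in Lemma \ref{lem:Transport} is modelled on Barthe's proof of Young's inequality \cite{Bar98}, and the Jacobi field estimate in Section \ref{sec:Curved} is taken from Berger and Kazdan \cite{BK80}.

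Null planes of half the dimension are essential for our argument. We do not treat other signatures. In particular, our results do not cover Foschi's conjecture on the light cone (see \cite{Fos07,NOT22}).\\

Notation: $\R_+=(0,\infty)$, $(a)_n=a(a+1)\cdots(a+n-1)$, $\langle f,g\rangle=\int f\overline g$ and $\widehat F(\eta)=\int F(y)e^{-iy\cdot\eta}\td y$. We write $f\propto g$ if $f$ is a positive constant multiple of $g$.

\section{The form $I_\lambda$}\label{sec:Form}

We first rewrite $I_\lambda$ as an absolutely convergent integral and evaluate it at the expected extremal function.

Let $\td\omega$ be the surface measure on $\Sph^{m-1}/\pm1$. Its total mass is $\varkappa=\pi^{m/2}/\Gamma(\frac m2)$, and $\td\eta=|k|^{m-1}\td k\td\omega$ for $\eta=k\omega$, $k\in\R$. We write the lines in $\R^m$ as $\ell=\{x^\perp+t\omega:t\in\R\}$ with $x^\perp\perp\omega$ and put $\td\ell=\td x^\perp\td\omega$. Then
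\begin{equation}
 \td x\td\omega=\td t\td\ell,\qquad\td x_1\td x_2=|t_1-t_2|^{m-1}\td t_1\td t_2\td\ell.\label{eq:BP}
\end{equation}
For a function on $\R^{2m}$ the Fourier transform is always taken in $y$ alone. With $\omega$ the direction of $x_1-x_2$ we define
\begin{equation}
 \mathcal B_\lambda(F_1,F_2):=\iint\frac{\td x_1\td x_2}{|x_1-x_2|^\lambda}\int_\R\widehat F_1(x_1,k\omega)\overline{\widehat F_2(x_2,k\omega)}\,|k|^{\lambda-1}\td k.\label{eq:DefB}
\end{equation}
Recall the distributional identity
\begin{equation}
 \int_\R|k|^{z-1}e^{-ikt}\td k=2^z\sqrt\pi\,\frac{\Gamma(\frac z2)}{\Gamma(\frac{1-z}{2})}\,|t|^{-z},\qquad0<\Re z<1.\label{eq:Riesz}
\end{equation}

\begin{lemma}\label{lem:PartialFT}
For $F_1,F_2\in C_c^\infty(\R^{2m})$ the integral \eqref{eq:DefB} converges absolutely and is holomorphic in $0<\Re\lambda<m$. For $0<\lambda<1$ we have
\begin{equation}
 \mathcal B_\lambda(F_1,F_2)=2^\lambda\sqrt\pi\,\Gamma(\tfrac\lambda2)\,I_\lambda(F_1,F_2).\label{eq:BvsI}
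\end{equation}
\end{lemma}

\begin{proof}
The $\widehat F_i$ have compact support in $x$ and decay rapidly in $\eta$, which gives the first claim. For fixed $x_1\neq x_2$, the product $\widehat F_1\overline{\widehat F_2}$ is the Fourier transform in $k$ of the image of $F_1\overline{F_2}\td y_1\td y_2$ under $(y_1,y_2)\mapsto\omega\cdot(y_1-y_2)$. Now use \eqref{eq:Riesz} and $|Q(z_1-z_2)|=|x_1-x_2|\,|\omega\cdot(y_1-y_2)|$.
\end{proof}

Thus \eqref{eq:BvsI} is the analytic continuation of $I_\lambda$. We shall see that \eqref{eq:DefB} converges absolutely for all $F_1,F_2\in L^p(\R^{2m})$.

On a single null plane the relevant function is $F_0(y):=(1+|y|^2)^{-\frac{m+s}{2}}$. Put $\beta:=\frac s2$. Writing $F_0$ as a Gamma integral of Gaussians we find $\widehat F_0(\eta)=\Phi(|\eta|)$, where
\begin{equation}
 \Phi(k)=\frac{\pi^{m/2}}{\Gamma(\frac{m+s}{2})}\int_0^\infty e^{-\tau-\frac{k^2}{4\tau}}\tau^\beta\dm\tau=\frac{2\pi^{m/2}}{\Gamma(\frac{m+s}{2})}\Big(\frac k2\Big)^\beta K_\beta(k).\label{eq:Phi}
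\end{equation}
The function $\Phi$ is positive, continuous and strictly decreasing on $[0,\infty)$. We call $F$ a \textit{standard function} if
\begin{equation*}
 F(y)=c\,\big(1+(y-b)\cdot\Sigma^{-1}(y-b)\big)^{-\frac{m+s}{2}}
\end{equation*}
with $c\in\mathbb C\setminus\{0\}$, $b\in\R^m$ and a positive definite matrix $\Sigma$. In this case
\begin{equation}
 \widehat F(k\omega)=c\,\sqrt{\det\Sigma}\;e^{-ik\,\omega\cdot b}\,\Phi\big(|k|\sqrt{\omega\cdot\Sigma\omega}\big).\label{eq:StdFT}
\end{equation}

Now let $q_0(x)=1+|x|^2$, $\Sigma_0(x)=q_0(x)I-xx^T$ and $d(\ell)=1+|x^\perp|^2$. For $x$ on a line $\ell$ of direction $\omega$ we have
\begin{equation}
 W=q_0\,(1+y\cdot\Sigma_0^{-1}y),\qquad\det\Sigma_0=q_0^{m-1},\qquad\omega\cdot\Sigma_0\omega=d,\qquad q_0=d+t^2.\label{eq:Wfibre}
\end{equation}
Hence $F_*:=W^{-m/p}$ is a standard function on each null plane, and
\begin{equation}
 \widehat F_*(x,k\omega)=q_0(x)^{-\frac{s+1}{2}}\,\Phi\big(|k|\sqrt{d(\ell)}\big).\label{eq:FstarFT}
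\end{equation}
Put
\begin{equation*}
 \mathbf c(z):=\int_0^\pi\sin^{z-1}\vartheta\td\vartheta=\frac{\sqrt\pi\,\Gamma(\frac z2)}{\Gamma(\frac{z+1}{2})}.
\end{equation*}
The substitution $t_i=\sqrt d\tan\vartheta_i$ shows that for $z>0$
\begin{equation}
 \iint\big((d+t_1^2)(d+t_2^2)\big)^{-\frac{z+1}{2}}|t_1-t_2|^{z-1}\td t_1\td t_2=\pi\,\mathbf c(z)\,d^{-\frac{z+1}{2}}.\label{eq:LineInt}
\end{equation}

\begin{lemma}\label{lem:Value}
For $0<\lambda<m$ we have $\mathcal B_\lambda(F_*,F_*)=2^\lambda\sqrt\pi\,\Gamma(\frac\lambda2)\,C_{m,\lambda}\|F_*\|_p^2$.
\end{lemma}

\begin{proof}
By \eqref{eq:BP}, \eqref{eq:FstarFT} and \eqref{eq:LineInt},
\begin{equation*}
 \mathcal B_\lambda(F_*,F_*)=\pi\,\mathbf c(s)\int d(\ell)^{-\frac{m+1}{2}}\td\ell\int_\R\Phi(|k|)^2|k|^{\lambda-1}\td k.
\end{equation*}
The first integral is $\varkappa\,\pi^{\frac{m-1}{2}}/\Gamma(\frac{m+1}{2})$. For the second we use the classical formula
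\begin{equation*}
 \int_0^\infty K_\beta(k)^2k^{m-1}\td k=\frac{2^{m-3}}{\Gamma(m)}\,\Gamma(\tfrac m2)^2\,\Gamma(\tfrac m2+\beta)\,\Gamma(\tfrac m2-\beta),
\end{equation*}
which is also the norm formula of \cite[Theorem B]{HKMM11} for $\Lambda_{2,0}^{m-2,s}$. The result is $\mathcal B_\lambda(F_*,F_*)=2^\lambda\pi^m\,\Gamma(\frac\lambda2)\,\mathbf c(s)\,V/\Gamma(m-\frac\lambda2)$. Since $\|F_*\|_p^2=V^{2-\lambda/m}$, the claim follows.
\end{proof}

\section{A sharp inequality on the null planes}\label{sec:Fibre}

The inner integral in \eqref{eq:DefB} leads us to define, for $F\in L^p(\R^m)$,
\begin{equation*}
 a_F(\omega):=\Big(\int_\R|\widehat F(k\omega)|^2|k|^{\lambda-1}\td k\Big)^{1/2}.
\end{equation*}
This section is devoted to the following estimate, in which $A:=\|a_{F_0}\|_r/\|F_0\|_p$.

\begin{theorem}[Affine Hausdorff--Young inequality]\label{thm:Fibre}
Let $0<s<m$. Then $\|a_F\|_{L^r(\td\omega)}\leq A\|F\|_p$ for all $F\in L^p(\R^m)$. For $F\neq0$, equality holds if and only if $F$ is a standard function.
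\end{theorem}

We use the sharp Hausdorff--Young inequality in the following form. For $1<t<2$ the quotient $\|\widehat F\|_{t'}/\|F\|_t$ attains its maximum $C_t$ at $e^{-|y|^2}$ (Beckner \cite{Bec75}). Every maximizer is of the form $c\exp(-y\cdot Py+\zeta\cdot y)$ with $P$ real and positive definite and $\zeta\in\mathbb C^m$ (Lieb \cite{Lie90}).

We also need a lemma on monotone maps.

\begin{lemma}\label{lem:Transport}
Let $1<t<2$. Let $T$ be a non-decreasing, locally absolutely continuous map from an open interval $\mathcal I\subseteq\R_+$ onto $\R_+$, and put $b_T=kT'(k)/T(k)$. For $\rho>0$ define
\begin{equation*}
 h_T(\rho):=\int_{\mathcal I}T^{\frac{mt}{2}}\,b_T^{\frac t2}\,e^{-tT\cosh v-m(1-\frac t2)v}\dm k,\qquad v=\log\frac{2\rho}{k}.
\end{equation*}
Then the norm of $h_T$ in $L^{1/(t-1)}(\R_+,\dm\rho)$ is largest for $T(k)=k$. If $T$ gives the same value, then $\mathcal I=\R_+$ and $T(k)=ck$ with a constant $c>0$.
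\end{lemma}

\begin{proof}
The norm is the supremum of $\int\chi^{2-t}h_T\dm\rho$ over all positive functions $\chi$ with $\int\chi\dm\rho=1$. If it is finite, it is attained at $\chi\propto h_T^{1/(t-1)}$. Given $\chi$, let $U$ be the increasing bijection of $\R_+$ with
\begin{equation*}
 \Gamma(\tfrac m2)\,\chi=U^{\frac m2}e^{-U}b_U,\qquad b_U=\rho\,U'(\rho)/U(\rho).
\end{equation*}
We introduce the variables
\begin{equation*}
 Y_1=(2-t)U,\qquad Y_2=\tfrac t2Te^v,\qquad u_1=Y_1+Y_2,\qquad u_2=\tfrac t2Te^{-v},
\end{equation*}
and the geometric mean $\bar Y=(\frac{Y_1}{2-t})^{2-t}(\frac{Y_2}{t-1})^{t-1}\leq u_1$. Since $u_1+u_2=(2-t)U+tT\cosh v$, there is a constant $C$ depending only on $m$ and $t$ such that
\begin{equation}
 \int\chi^{2-t}h_T\dm\rho=C\iint(\bar Yu_2)^{\frac m2}e^{-u_1-u_2}\,b_U^{2-t}\,b_T^{\frac t2}\dm k\dm\rho.\label{eq:Transport}
\end{equation}
The Jacobian of $(\log\rho,\log k)\mapsto(u_1,\log u_2)$ is
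\begin{equation*}
 D=\det\begin{pmatrix}Y_1b_U+Y_2&Y_2(b_T-1)\\-1&b_T+1\end{pmatrix}=Y_1b_Ub_T+Y_1b_U+2Y_2b_T.
\end{equation*}
The inequality of arithmetic and geometric means with weights $1-\frac t2$, $1-\frac t2$, $t-1$ gives
\begin{equation}
 D\geq2\,\bar Y\,b_U^{2-t}\,b_T^{\frac t2}.\label{eq:Jacobian}
\end{equation}
Because $m\geq2$, the integrand in \eqref{eq:Transport} is therefore at most $\frac12u_1^{m/2-1}u_2^{m/2}e^{-u_1-u_2}D$.

The map $(\rho,k)\mapsto(u_1,u_2)$ is injective. Indeed, on a level set of $u_2$ the variable $\rho=tkT/(4u_2)$ increases strictly with $k$ and $Y_2=t^2T^2/(4u_2)$ does not decrease, so $u_1$ increases strictly. The map is differentiable almost everywhere. The area formula now bounds \eqref{eq:Transport} by $\frac C2\Gamma(\frac m2)^2$.

For $T(k)=k$ one finds $h_T\propto(\rho^{m/2}e^{-t'\rho})^{t-1}$, so the optimal $\chi$ has $U=t'\rho$. Then $b_U=b_T=1$, $\bar Y=u_1=t'\rho$ and $u_2=tk^2/(4\rho)$, and all our estimates are equalities. If another $T$ attains the bound, then \eqref{eq:Jacobian} is an equality almost everywhere for its optimal $\chi$. Hence the first two terms of $D$ agree, that is, $b_T=1$. So $T(k)=ck$, and $\mathcal I=\R_+$ because $T$ is onto.
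\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Fibre}]
For a standard function \eqref{eq:StdFT} gives
\begin{equation}
 a_F(\omega)=|c|\sqrt{\det\Sigma}\;(\omega\cdot\Sigma\omega)^{-\lambda/4}\,a_{F_0},\label{eq:aStd}
\end{equation}
where $a_{F_0}$ is constant. Since $r\lambda=2m$ and $\int(\omega\cdot\Sigma\omega)^{-m/2}\td\omega=\varkappa/\sqrt{\det\Sigma}$, every standard function satisfies $\|a_F\|_r=A\|F\|_p$. We treat general $F$ in five steps.

\medskip\noindent(1) \textit{Duality.} Call a measurable function $\sigma:\R^m\setminus\{0\}\to(0,\infty]$ a \textit{gauge} if $\sigma(k\eta)=|k|\sigma(\eta)$ for $k\neq0$ and $\int\sigma^{-m}\td\omega=\varkappa$. The image of Lebesgue measure on $\{\sigma<\infty\}$ under a gauge is $2\varkappa k^m\dm k$, the same as for $|\eta|$. The Fourier transform maps $L^p$ to the Lorentz space $L^{r,p}\subseteq L^{r,2}$ (see \cite[Chapter V]{SW71}). Hence
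\begin{equation}
 \int a_F^2\,\sigma^{-s}\td\omega=\int|\widehat F|^2\sigma^{-s}\td\eta\leq C\|F\|_p^2\label{eq:Paley}
\end{equation}
with some $C$ independent of $\sigma$. The exponents $\frac r2$ and $\frac ms$ are conjugate, so $\|a_F\|_r$ is finite and
\begin{equation*}
 \varkappa^{\theta/2}\|a_F\|_r=\max|\langle\widehat F,H\rangle|,
\end{equation*}
where the maximum is over all gauges $\sigma$ and all $H$ with $\int\sigma^s|H|^2\td\eta=1$. For $F_0$ it is attained at $\sigma=|\eta|$ and $H_0\propto|\eta|^{-\beta}K_\beta(|\eta|)$. We refer to $(F_0,|\eta|,H_0)$ as \textit{the model}. After normalizing $\|F\|_p=\|F_0\|_p$ we have to prove
\begin{equation}
 |\langle\widehat F,H\rangle|\leq\langle\widehat F_0,H_0\rangle.\label{eq:Goal}
\end{equation}

\medskip\noindent(2) \textit{Decomposition of $F$ and $H$.} Write $F=\epsilon\,w^{-\frac m2-\beta}$ with $|\epsilon|=1$ and $0<w\leq\infty$. Then $\int w^{-m}=\|F\|_p^p$. For $\tau>0$ and $\Re z\geq0$ put
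\begin{equation*}
 F_\tau:=\epsilon\,\tau^{\frac m2}e^{-\tau w}\in L^1\cap L^\infty,\qquad F^{(z)}:=\int_0^\infty F_\tau\,\tau^z\dm\tau=\Gamma(\tfrac m2+z)\,\epsilon\,w^{-\frac m2-z}.
\end{equation*}

Let $g(k)^2\dm k$ be the image of the probability measure $\sigma^s|H|^2\td\eta$ under $\sigma$. In the model it is $g_0(k)^2\dm k$ with $g_0^2\propto k^mK_\beta(k)^2$. Let $\mathcal I$ be the open interval on which $0<\int_0^kg^2\dm k<1$, and let $T:\mathcal I\to\R_+$ be the non-decreasing map which sends $g^2\dm k$ to $g_0^2\dm k$. It satisfies the assumptions of Lemma \ref{lem:Transport}, and
\begin{equation}
 g^2=g_0(T)^2\,b_T.\label{eq:MA}
\end{equation}
Outside $\sigma^{-1}(\mathcal I)$ the function $H$ vanishes almost everywhere. With $k=\sigma(\eta)$, $T=T(k)$ and $v=\log\frac{2\rho}{k}$ we put
\begin{equation}
 H_\rho:=\frac{(k/2)^\beta e^{-T\cosh v}}{2K_\beta(T)}\,H,\qquad H^{(z)}:=\int_0^\infty H_\rho\,\rho^{-z}\dm\rho=\Big(\frac k2\Big)^{\beta-z}\frac{K_z(T)}{K_\beta(T)}\,H.\label{eq:Hrho}
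\end{equation}
In particular $H^{(\beta)}=H$. By \eqref{eq:MA} the $H_\rho$ are bounded in $L^2$, and for real $\kappa$
\begin{equation}
 \|F^{(i\kappa)}\|_2^2=|\Gamma(\tfrac m2+i\kappa)|^2\|F\|_p^p,\qquad\|H^{(i\kappa)}\|_2^2=2^{-s}\int_0^\infty\frac{K_{i\kappa}(k)^2}{K_\beta(k)^2}\,g_0(k)^2\dm k.\label{eq:L2norms}
\end{equation}
Both norms are finite and have the same value as in the model. In the model $T=k$, and
\begin{equation}
 \widehat F_\tau=\pi^{\frac m2}e^{-\tau-|\eta|^2/4\tau},\qquad H_\rho=c_0\,\widehat F_\rho\label{eq:Model}
\end{equation}
with $c_0>0$ independent of $\rho$.

\medskip\noindent(3) \textit{The Poisson integral.} Let $P(\kappa)=\frac{\beta}{\pi(\beta^2+\kappa^2)}$. For real $\xi$,
\begin{equation*}
 e^{\beta\xi}=\int_\R e^{i\kappa\xi}P(\kappa)\td\kappa+2\sinh(\beta\xi)\,\mathbf 1_{\xi>0},
\end{equation*}
because the integral equals $e^{-\beta|\xi|}$. We take $\xi=\log(\tau/\rho)$, multiply by $\langle\widehat F_\tau,H_\rho\rangle$ and integrate with respect to $\dm\tau\dm\rho$. This gives
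\begin{multline}
 \Gamma(\tfrac m2+\beta)\langle\widehat F,H\rangle=\int_\R\big\langle\widehat{F^{(i\kappa)}},H^{(-i\kappa)}\big\rangle P(\kappa)\td\kappa\\
 +\int_0^\infty2\sinh(\beta\xi)\int_0^\infty\langle\widehat F_{e^\xi\rho},H_\rho\rangle\dm\rho\td\xi.\label{eq:Split}
\end{multline}
To justify this, restrict first to $\tau,\rho\in[1/n,n]$ and let $n\to\infty$. The truncated versions of $F^{(z)}$ and $H^{(z)}$ are dominated pointwise by $|F^{(\Re z)}|$ and $|H^{(\Re z)}|$. So the left hand side converges by \eqref{eq:Paley}, and the first term on the right converges by \eqref{eq:L2norms}. In the model the last term has a positive integrand and is therefore finite. In general it converges absolutely by step (4).

By \eqref{eq:Model} we have $H^{(-i\kappa)}=c_0\widehat{F^{(i\kappa)}}$ in the model. Hence \eqref{eq:L2norms}, Plancherel's theorem and the Cauchy--Schwarz inequality show that the modulus of the first term on the right of \eqref{eq:Split} is largest in the model.

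\medskip\noindent(4) \textit{The remainder.} Fix $\xi>0$ and put $\tau=e^\xi\rho$, $t=1+e^{-\xi}\in(1,2)$ and $\gamma=m(\frac1t-\frac12)$. Then
\begin{align}
 \int_0^\infty|\langle\widehat F_\tau,H_\rho\rangle|\dm\rho&\leq C_t\int_0^\infty\|F_\tau\|_t\|H_\rho\|_t\dm\rho\label{eq:HY}\\
 &\leq C_te^{-\gamma\xi}\Big(\int_0^\infty\big(\tau^\gamma\|F_\tau\|_t\big)^t\dm\tau\Big)^{\frac1t}\Big(\int_0^\infty\big(\rho^{-\gamma}\|H_\rho\|_t\big)^{t'}\dm\rho\Big)^{\frac1{t'}}.\label{eq:Holder}
\end{align}
Both steps are equalities in the model. For \eqref{eq:HY} note that $F_\tau$ is a Gaussian and $H_\rho\propto\widehat F_\tau^{\,t'-1}$, since $t'-1=\tau/\rho$. The two integrands in \eqref{eq:Holder} are multiples of $\tau^{m/2}e^{-t\tau}$ and $\rho^{m/2}e^{-t'\rho}$, and $t\tau=t'\rho$.

The first integral in \eqref{eq:Holder} always equals $\Gamma(m)\,t^{-m}\|F\|_p^p$. For the second we condition Lebesgue measure on $\sigma=k$. The conditional mean of $|H|^2$ is $g(k)^2k^{-m-s}/(2\varkappa)$, and by Jensen's inequality the conditional mean of $|H|^t$ is at most the $\frac t2$-th power of this number. Together with \eqref{eq:MA} and \eqref{eq:Hrho} we obtain
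\begin{equation*}
 \big(\rho^{-\gamma}\|H_\rho\|_t\big)^t\leq C\,h_T(\rho),
\end{equation*}
where $C$ depends only on $m,s,t$ and equality holds in the model. Since $t'/t=1/(t-1)$, Lemma \ref{lem:Transport} shows that \eqref{eq:Holder} is largest in the model. This proves \eqref{eq:Goal}.

\medskip\noindent(5) \textit{Equality.} Suppose equality holds in \eqref{eq:Goal}. Then for some $\xi$ all estimates of step (4) are equalities. By Lemma \ref{lem:Transport} we have $T(k)=ck$. By \eqref{eq:HY} and Lieb's theorem some $F_\tau$ is a Gaussian, so that
\begin{equation*}
 w=w_0+(y-b)\cdot P(y-b),\qquad\epsilon=\epsilon_0\,e^{i\eta_0\cdot y}
\end{equation*}
with $P$ positive definite. Here $w_0>0$, because $w$ is positive and $w^{-m}$ is integrable. Equality in \eqref{eq:HY} also forces
\begin{equation*}
 |H_\rho|\propto|\widehat F_\tau|^{t'-1}\propto\exp\big(-(\eta-\eta_0)\cdot P^{-1}(\eta-\eta_0)/4\rho\big)
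\end{equation*}
for almost every $\rho$. On the other hand $T\cosh v=c(\rho+\sigma^2/4\rho)$ in \eqref{eq:Hrho}. Comparing two values of $\rho$ we find that $c\,\sigma(\eta)^2-(\eta-\eta_0)\cdot P^{-1}(\eta-\eta_0)$ is constant. As $\sigma$ is even, $\eta_0=0$. Thus $F$ is a standard function.
\end{proof}

\section{A sharp inequality on the line}\label{sec:Line}

Our second ingredient compares two powers of the distance on $\R$. Put $N:=\mathbf c(s)\,\mathbf c(m)^{-\theta}$, and recall that $\frac1r=\frac{1-\theta}{2}$. In double integrals, functions with index $i$ are evaluated at $t_i$.

\begin{theorem}[Four function inequality]\label{thm:Line}
Let $0<s<m$. Let $\alpha_1,\alpha_2,f_1,f_2:\R\to[0,\infty)$ be measurable, and assume that $\int\alpha_1$, $\int\alpha_2$ and $E:=\iint f_1f_2\,|t_1-t_2|^{m-1}\td t_1\td t_2$ are finite. Then
\begin{equation}
 \iint(\alpha_1\alpha_2)^{\frac1r}(f_1f_2)^\theta\,|t_1-t_2|^{s-1}\td t_1\td t_2\leq N\Big(\int\alpha_1\int\alpha_2\Big)^{\frac1r}E^\theta.\label{eq:Line}
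\end{equation}
If the right hand side is positive, equality holds if and only if there is a positive polynomial $q$ of degree two with $\alpha_i\propto q^{-1}$ and $f_i\propto q^{-\frac{m+1}{2}}$ almost everywhere $(i=1,2)$.
\end{theorem}

For the proof we may assume that $\int\alpha_i=1$ and that the sets $\Omega_i=\{\alpha_if_i>0\}$ have positive measure. On $\Omega_i$ put
\begin{equation*}
 \phi_i:=(f_i/\sqrt{\alpha_i})^{1/m},\qquad u_{i,z}:=\sqrt{\alpha_i}\,\phi_i^z,
\end{equation*}
and extend $u_{i,z}$ by zero. On $\Omega_1\times\Omega_2$ put
\begin{equation*}
 \delta:=\phi_1\phi_2\,|t_1-t_2|,\qquad\td\nu:=\frac{\sqrt{\alpha_1\alpha_2}}{|t_1-t_2|}\td t_1\td t_2,\qquad B(z):=\frac{1}{\mathbf c(z)}\int\delta^z\td\nu.
\end{equation*}
The left hand side of \eqref{eq:Line} is $\mathbf c(s)B(s)$, and $\mathbf c(m)B(m)\leq E$. On the imaginary axis we define $B$ by the formula which \eqref{eq:Riesz} suggests, namely
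\begin{equation}
 B(z)=\frac{\Gamma(\frac{1+z}{2})}{\Gamma(\frac{1-z}{2})}\cdot\frac{1}{2\pi}\int_\R\widehat{u_{1,z}}(-k)\,\widehat{u_{2,z}}(k)\Big(\frac{2}{|k|}\Big)^z\td k.\label{eq:BFourier}
\end{equation}
By Plancherel's theorem $B(i\kappa)$ is continuous in $\kappa\in\R$ and $|B(i\kappa)|\leq1$.

\begin{lemma}[Poisson formula with positive remainder]\label{lem:Poisson}
For $\sigma>0$ let
\begin{equation*}
 R_\sigma(\xi):=\frac1\pi\int_0^\xi\frac{\cosh(\sigma(\xi-v))}{\sqrt{e^{2v}-1}}\td v\quad(\xi>0),\qquad R_\sigma(\xi):=0\quad(\xi\leq0).
\end{equation*}
Then, with the value $+\infty$ allowed on both sides,
\begin{equation}
 B(\sigma)=\frac\sigma\pi\int_\R\frac{\Re B(i\kappa)}{\sigma^2+\kappa^2}\td\kappa+2\sigma\int R_\sigma(\log\delta)\td\nu.\label{eq:Poisson}
\end{equation}
\end{lemma}

\begin{proof}
Replace $\Omega_i$ by the subset on which $|t|$, $\alpha_i$, $\phi_i$ and $1/\phi_i$ are at most $n$. As $n\to\infty$, the two integrals with respect to $\nu$ converge monotonically, and $B(i\kappa)$ converges boundedly. So it suffices to treat the truncated sets.

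In that case $B$ is holomorphic in $\Re z>0$, and by \eqref{eq:Riesz} it is given by \eqref{eq:BFourier} for $0<\Re z<1$. Hence it is continuous up to the imaginary axis. Fix $x_0>\sigma$. By Stirling's formula $|B(z)|\leq C(1+|z|)^{1/2}$ for $0\leq\Re z\leq x_0$; here we use \eqref{eq:BFourier} for $\Re z\leq\frac14$ and the definition of $B$ for $\Re z\geq\frac14$. The residue theorem gives
\begin{equation}
 \frac{1}{2\pi i}\int_{\Re z=x_0}\frac{B(z)}{z^2-\sigma^2}\td z=\frac{B(\sigma)}{2\sigma}-\frac{1}{2\pi}\int_\R\frac{B(i\kappa)}{\sigma^2+\kappa^2}\td\kappa.\label{eq:Residue}
\end{equation}
Now
\begin{equation*}
 \frac{1}{z\,\mathbf c(z)}=\frac1\pi\int_0^{\pi/2}\sin^z\vartheta\td\vartheta=\frac1\pi\int_0^\infty\frac{e^{-zv}}{\sqrt{e^{2v}-1}}\td v,
\end{equation*}
and $z/(z^2-\sigma^2)$ is the Laplace transform of $\cosh(\sigma v)$. So the continuous function $R_\sigma$ has the Laplace transform $\mathbf c(z)^{-1}(z^2-\sigma^2)^{-1}$, which is integrable on the line $\Re z=x_0$. By Laplace inversion and Fubini's theorem the left hand side of \eqref{eq:Residue} equals $\int R_\sigma(\log\delta)\td\nu$. Taking real parts we get \eqref{eq:Poisson}.
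\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Line}]
We multiply $f_1$ by a constant so that $B(m)=1$. It then suffices to show $B(s)\leq1$. By Lemma \ref{lem:Poisson},
\begin{equation}
 \frac{1-B(\sigma)}{\sigma}=\frac1\pi\int_\R\frac{1-\Re B(i\kappa)}{\sigma^2+\kappa^2}\td\kappa-2\int R_\sigma(\log\delta)\td\nu.\label{eq:Monotone}
\end{equation}
The numerator $1-\Re B(i\kappa)$ is non-negative, and $R_\sigma$ increases with $\sigma$. Hence \eqref{eq:Monotone} is a non-increasing function of $\sigma$. It vanishes at $\sigma=m$, so it is non-negative at $\sigma=s$. This proves \eqref{eq:Line}.

The functions in the statement give equality by \eqref{eq:LineInt}. Conversely, suppose that equality holds. Then \eqref{eq:Monotone} has the same value at $s$ and $m$. This forces $B(i\kappa)=1$ for all $\kappa$ and $\delta\leq1$ almost everywhere with respect to $\nu$. Therefore $B(\sigma)=1$ for all $\sigma\geq0$. We use this for $\sigma=0,1,3$. From $B(0)=1$ we get $\alpha_1=\alpha_2$. With $h_i:=u_{i,3}$ the other two identities read
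\begin{equation}
 \int u_{1,1}\int u_{2,1}=\pi,\qquad\iint h_1h_2\,(t_1-t_2)^2\td t_1\td t_2=\frac\pi2.\label{eq:OneThree}
\end{equation}
By the second one, $h_i$ has finite mass $M_i>0$, and $h_i/M_i$ has a finite mean $\bar t_i$ and a finite variance $v_i>0$. Moreover, with $D_i=M_i^2v_i$,
\begin{equation*}
 \frac\pi2=M_1M_2\big(v_1+v_2+(\bar t_1-\bar t_2)^2\big)\geq2\sqrt{D_1D_2}.
\end{equation*}
The polynomial $q_i(t)=M_i\big((t-\bar t_i)^2+v_i\big)$ satisfies $\int h_iq_i=2D_i$ and $\int q_i^{-1}=\pi/\sqrt{D_i}$. H\"older's inequality gives
\begin{equation}
 \int u_{i,1}=\int\alpha_i^{1/3}\,(h_iq_i)^{1/3}\,q_i^{-1/3}\leq\big(2\pi\sqrt{D_i}\big)^{1/3}.\label{eq:Holder3}
\end{equation}
The product of these two bounds is at most $\pi$. By \eqref{eq:OneThree}, equality must hold in \eqref{eq:Holder3}, so that $\alpha_i\propto h_iq_i\propto q_i^{-1}$. Hence $\phi_i\propto q_i^{-1/2}$ and $f_i\propto q_i^{-(m+1)/2}$. Finally $q_1\propto q_2$, since $\alpha_1=\alpha_2$.
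\end{proof}

\section{The best constant and the extremal functions}\label{sec:Main}

We can now prove Theorem A by combining Theorems \ref{thm:Fibre} and \ref{thm:Line}.

\begin{proof}[Proof of the inequality in Theorem A]
Let $F_1,F_2\in L^p(\R^{2m})$ and put
\begin{equation*}
 a_i(x,\omega):=a_{F_i(x,\cdot)}(\omega),\qquad f_i(x):=\|a_i(x,\cdot)\|_r^p,\qquad\alpha_i(x,\omega):=f_i(x)^{1-\frac rp}\,a_i(x,\omega)^r,
\end{equation*}
with $\alpha_i=0$ where $f_i=0$. Then $a_i=\alpha_i^{1/r}f_i^\theta$ almost everywhere, and $\int\alpha_i\td\omega=f_i$. For a line $\ell$ of direction $\omega$ let
\begin{equation*}
 L_i(\ell):=\int_\ell\alpha_i(\cdot,\omega)\td t,\qquad E(\ell):=\iint_{\ell\times\ell}f_1f_2\,|t_1-t_2|^{m-1}\td t_1\td t_2.
\end{equation*}
By \eqref{eq:BP} we have $\int L_i\td\ell=\int f_i$ and $\int E\td\ell=\int f_1\int f_2$. We apply in turn the Cauchy--Schwarz inequality in $k$, Theorem \ref{thm:Line}, H\"older's inequality with $\frac2r+\theta=1$, and Theorem \ref{thm:Fibre}:
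\begin{align}
 |\mathcal B_\lambda(F_1,F_2)|&\leq\int\!\iint_{\ell\times\ell}a_1a_2\,|t_1-t_2|^{s-1}\td t_1\td t_2\td\ell\label{eq:Chain1}\\
 &\leq N\int(L_1L_2)^{\frac1r}E^\theta\td\ell\label{eq:Chain2}\\
 &\leq N\Big(\int f_1\int f_2\Big)^{\frac1p}\label{eq:Chain3}\\
 &\leq NA^2\,\|F_1\|_p\|F_2\|_p.\label{eq:Chain4}
\end{align}
This also shows that \eqref{eq:DefB} converges absolutely.

For $F_1=F_2=F_*$ all four steps are equalities. For \eqref{eq:Chain1} this follows from \eqref{eq:FstarFT}, and for \eqref{eq:Chain4} from \eqref{eq:Wfibre}. Further, by \eqref{eq:aStd},
\begin{equation}
 a_i\propto q_0^{-\frac{s+1}{2}}d^{-\frac\lambda4},\qquad f_i\propto q_0^{-\frac{m+1}{2}},\qquad\alpha_i\propto q_0^{-1}d^{-\frac m2}.\label{eq:Profiles}
\end{equation}
This gives equality in \eqref{eq:Chain2}. By \eqref{eq:LineInt} the functions $L_1$, $L_2$ and $E$ are multiples of $d^{-(m+1)/2}$, which gives equality in \eqref{eq:Chain3}. Hence $NA^2=2^\lambda\sqrt\pi\,\Gamma(\frac\lambda2)\,C_{m,\lambda}$ by Lemma \ref{lem:Value}, and the inequality follows from \eqref{eq:BvsI}.
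\end{proof}

\begin{proof}[Proof of the equality statement in Theorem A]
The quotient $I_\lambda(F_1,F_2)/(\|F_1\|_p\|F_2\|_p)$ is invariant under similarities, by \eqref{eq:DefI} and analytic continuation. So the functions in the statement give equality. Conversely, let $F_1,F_2\neq0$ give equality. We may assume $\mathcal B_\lambda(F_1,F_2)>0$. Then \eqref{eq:Chain1}--\eqref{eq:Chain4} are all equalities. In what follows we disregard null sets.

\medskip\noindent(1) \textit{The functions $f_i$.} Let $S_i=\{f_i>0\}$. If a line meets both $S_1$ and $S_2$ in positive measure, then $E(\ell)>0$, and $L_i(\ell)>0$ by equality in \eqref{eq:Chain3}. By Theorem \ref{thm:Line}, almost every such line lies in $S_1\cap S_2$. By \eqref{eq:BP} this gives $|S_1\setminus S_2|\,|S_2|=|S_2\setminus S_1|\,|S_1|=0$, so $S_1=S_2$. In the same way $|S_1|\,|\R^m\setminus S_1|=0$. Thus $f_1,f_2>0$ on $\R^m$.

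On almost every line, $f_1/f_2$ is constant and $q:=f_1^{-2/(m+1)}$ is a polynomial of degree two. Hence $f_1\propto f_2$, and $q$ is a polynomial of degree two on $\R^m$. For the last point, choose a basis of directions for which almost all parallel lines have the stated property. Lagrange interpolation in one variable after another shows that $q$ is a polynomial, and its degree can be read off on a generic line.

Since $q>0$ almost everywhere and $q^{-(m+1)/2}$ is integrable, the quadratic part of $q$ is positive definite and $\min q>0$. By equality in \eqref{eq:Chain4} we have $f_i(x)=A^p\int|F_i(x,y)|^p\td y$. After a similarity $(x,y)\mapsto(Lx+x_0,(L^T)^{-1}y)$ we may therefore assume $q\propto q_0$.

\medskip\noindent(2) \textit{The functions $a_i$.} On almost every line $\alpha_i$ is a multiple of $q_0^{-1}$. Equality in \eqref{eq:Chain3} gives $L_i\propto E\propto d^{-(m+1)/2}$, which determines this multiple. So \eqref{eq:Profiles} holds.

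\medskip\noindent(3) \textit{The functions $F_i$.} By Theorem \ref{thm:Fibre}, $F_i(x,\cdot)$ is a standard function, say with parameters $c_i(x)$, $b_i(x)$, $\Sigma_i(x)$. Comparing the dependence on $\omega$ in \eqref{eq:aStd} and \eqref{eq:Profiles} we get $\Sigma_i(x)=\rho_i(x)^2\,\Sigma_0(x)$ with $\rho_i(x)>0$. Equality in \eqref{eq:Chain1} means that for almost all $(x_1,x_2)$ the two functions
\begin{equation*}
 k\longmapsto c_i(x_i)\,e^{-ik\,\omega\cdot b_i(x_i)}\,\Phi\big(|k|\,\rho_i(x_i)\sqrt d\big),\qquad i=1,2,
\end{equation*}
are positive multiples of each other. Since $\Phi$ is positive and strictly decreasing,
\begin{equation*}
 \arg c_1(x_1)=\arg c_2(x_2),\qquad\rho_1(x_1)=\rho_2(x_2),\qquad(x_1-x_2)\cdot\big(b_1(x_1)-b_2(x_2)\big)=0.
\end{equation*}
So $\arg c_i$ and $\rho_i=\rho$ are constant, and then $|c_i|\propto q_0^{-(m+s)/2}$ by \eqref{eq:aStd} and \eqref{eq:Profiles}.

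Inserting $m+1$ generic points $x_2$ into the third equation and taking differences shows that $b_1$ is affine, and likewise $b_2$. The equation is then a polynomial identity. Expanding it in $x_1-x_2$ gives $b_1(x)=b_2(x)=Sx+b$ with $S$ skew-symmetric. By \eqref{eq:Wfibre}, both $F_i$ are multiples of $(W\circ\gamma)^{-m/p}$ for the similarity $\gamma(x,y)=(x,(y-Sx-b)/\rho)$.
\end{proof}

\section{Curved ultrahyperbolic equations}\label{sec:Curved}

The geometry of the base entered Section \ref{sec:Main} only through \eqref{eq:BP}. Here we replace $\R^m$ by a complete simply connected manifold $M$ without conjugate points, and we take $s=1$.

Any two points of $M$ lie on a unique geodesic. Parametrizing geodesics by arc length $t$, we have
\begin{equation}
 \td x\td\omega=\td t\td\ell,\qquad\td x_1\td x_2=J(t_1,t_2)\td t_1\td t_2\td\ell.\label{eq:Santalo}
\end{equation}
The first formula defines $\td\ell$. The second comes from polar coordinates at $x_1$: if $Y$ is the matrix Jacobi field normal to $\ell$ with $Y(t_1)=0$ and $Y'(t_1)=I$ in a parallel orthonormal frame, then $J(t_1,t_2)=|\det Y(t_2)|$.

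\begin{lemma}\label{lem:CurvedLine}
For $s=1$ the inequality \eqref{eq:Line} holds on every geodesic of $M$, with $J(t_1,t_2)$ in place of $|t_1-t_2|^{m-1}$ in the definition of $E$.
\end{lemma}

\begin{proof}
By monotone convergence we may assume that all four functions are supported in $[-n,n]$. Let $Z$ be the matrix Jacobi field with $Z(-n-1)=0$ and $Z'(-n-1)=I$. It is invertible on $[-n,n]$ because there are no conjugate points, and $Z^TZ'$ is symmetric. Reduction of order gives
\begin{equation*}
 Y(t_2)=Z(t_2)\int_{t_1}^{t_2}(Z^TZ)^{-1}\td t\;Z(t_1)^T.
\end{equation*}
Put $\chi=|\det Z|^{1/(m-1)}$ and introduce a new parameter $\tau$ by $\td\tau=\chi^{-2}\td t$. As in \cite{BK80}, Minkowski's determinant inequality yields
\begin{equation*}
 J(t_1,t_2)\geq\big(\chi(t_1)\,\chi(t_2)\,|\tau_1-\tau_2|\big)^{m-1}.
\end{equation*}
Now apply Theorem \ref{thm:Line} in the variable $\tau$ to $\chi^2\alpha_i$ and $\chi^{m+1}f_i$. For $s=1$ we have $\frac2r+(m+1)\theta=2$, so the left hand side is unchanged. The integrals $\int\alpha_i$ are unchanged as well, and the new value of $E$ is at most $\iint f_1f_2\,J\td t_1\td t_2$.
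\end{proof}

\begin{proof}[Proof of Theorem D]
Let $\|\psi\|^2$ denote the double integral in the statement, and let $F\in C_c^\infty(TM)$. We take Fourier transforms along the fibres and define $a(x,\omega)$ as in Section \ref{sec:Main}. By \eqref{eq:Solution} and \eqref{eq:Santalo},
\begin{equation}
 \langle F,u\rangle=\int\!\!\int_\R\Big(\int_\ell\widehat F(\ell(t),k\dot\ell(t))\td t\Big)\overline{\psi(k\dot\ell)}\,|k|^{m-1}\td k\td\ell.\label{eq:Dual}
\end{equation}
The inequalities of Cauchy--Schwarz and Minkowski give
\begin{equation*}
 |\langle F,u\rangle|^2\leq\|\psi\|^2\int\Big(\int_\ell a\td t\Big)^2\td\ell.
\end{equation*}
The last integral has the form of the right hand side of \eqref{eq:Chain1}. By Lemma \ref{lem:CurvedLine} and \eqref{eq:Santalo}, the estimates \eqref{eq:Chain2}--\eqref{eq:Chain4} remain valid and bound it by $NA^2\|F\|_p^2$. Hence $\|u\|_r^2\leq NA^2\|\psi\|^2$, where
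\begin{equation*}
 NA^2=2^{m-1}\sqrt\pi\,\Gamma(\tfrac{m-1}{2})\,C_{m,m-1}=\frac{2^m\pi^{m+1}}{(m-1)V^{1/m}}.
\end{equation*}
For $M=\R^m$, \eqref{eq:Dual} shows that the supremum of $|\langle F,u\rangle|^2$ over $\|\psi\|=1$ is $\mathcal B_{m-1}(F,F)$. So in this case the constant is best possible by Theorem A.
\end{proof}

\section{Applications to representation theory}\label{sec:RepTh}

It remains to pass to the compact picture and to prove Theorems B and C.

An even function on $X=\Sph^m\times\Sph^m$ extends to an even function of any prescribed degree of homogeneity on the isotropic cone in $\R^{m+1,m+1}$. In this way $G=O(m+1,m+1)$ acts on even functions on $X$. The action of degree $-m-s$ is isometric on $L^p(X)$, and the action of degree $-m+s$ is isometric on $L^r(X)$. For points $(\xi_1,\zeta_1)$ and $(\xi_2,\zeta_2)$ of $X$ put $\Delta:=\xi_1\cdot\xi_2-\zeta_1\cdot\zeta_2$. The Knapp--Stein operator intertwines these two actions, and for $0<\lambda<1$ it is given by
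\begin{equation}
 \langle\mathcal A_s\phi_1,\phi_2\rangle=\frac{\iint\phi_1\overline{\phi_2}\,|\Delta|^{-\lambda}}{\iint|\Delta|^{-\lambda}}.\label{eq:KnappStein}
\end{equation}
Its eigenvalues are the numbers \eqref{eq:EigVal} (see \cite{BOO96}, \cite[Section 3.9]{KO03a}, or Lemma 7.9.1 in the arXiv version of \cite{KM11}). They are holomorphic and bounded by $1$ in $\Re s>0$, and this defines the analytic continuation of $\mathcal A_s$.

\begin{proof}[Proof of Theorem B]
The map
\begin{equation*}
 \iota(x,y):=W^{-\frac12}\big((1-x\cdot y,\;x+y),\;(1+x\cdot y,\;x-y)\big)
\end{equation*}
identifies $\R^{2m}$ with an open subset of full measure in $X/\pm1$. A direct computation gives
\begin{equation*}
 \Delta(\iota(z_1),\iota(z_2))=-2\,Q(z_1-z_2)\,W(z_1)^{-\frac12}W(z_2)^{-\frac12}.
\end{equation*}
In particular $\iota$ is conformal, and the probability measure pulls back to $V^{-1}W^{-m}\td z$. For even functions $\phi_i$ on $X$ put $F_i=F_*\cdot(\phi_i\circ\iota)$. Then $\|F_i\|_p=\|F_*\|_p\|\phi_i\|_p$.

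For $0<\lambda<1$ the formula \eqref{eq:DefI} holds on all of $L^p$, by Theorem A and approximation. So \eqref{eq:KnappStein} becomes
\begin{equation}
 \langle\mathcal A_s\phi_1,\phi_2\rangle=\frac{I_\lambda(F_1,F_2)}{C_{m,\lambda}\|F_*\|_p^2}.\label{eq:Transfer}
\end{equation}
If $\phi_i\circ\iota\in C_c^\infty(\R^{2m})$, both sides are analytic in $\lambda$, and \eqref{eq:Transfer} holds for $0<\lambda<m$. Such functions are dense among the even functions in $L^2(X)$ and in $L^p(X)$. Hence Theorem A gives $\|\mathcal A_s\phi\|_r\leq\|\phi\|_p$, and \eqref{eq:Transfer} extends to $L^p(X)$.

By invariance, equality holds on the $G$-orbits of the constants. Conversely, if $\phi\neq0$ gives equality, then the corresponding $F$ is a multiple of $(W\circ\gamma)^{-m/p}$ by Theorem A. Since $W(x,-y)=W(x,y)$, we may assume that $\gamma$ multiplies $Q$ by a positive constant. Such a similarity is induced by an element of $G$, so $\phi$ lies in the orbit of a constant.
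\end{proof}

\begin{proof}[Proof of Theorem C]
It suffices to consider finite sums $u=\sum u_{a,b}$. Then $u=\mathcal A_s\phi$ with $\phi=\sum e_{a,b}(s)^{-1}u_{a,b}$. For $0<s\leq1$ the operator $\mathcal A_s$ is positive semidefinite. Hence for every smooth even $\phi_1$, Theorem B gives
\begin{equation*}
 |\langle u,\phi_1\rangle|^2\leq\langle\mathcal A_s\phi,\phi\rangle\,\langle\mathcal A_s\phi_1,\phi_1\rangle\leq\|\phi_1\|_p^2\sum e_{a,b}(s)^{-1}\|u_{a,b}\|_2^2.
\end{equation*}
The inequality follows by duality. The sum equals $\langle\mathcal A_s\phi,\phi\rangle$ and is therefore $G$-invariant.
\end{proof}

As on the sphere (see \cite{Bec93}), the limit $s\to0$ gives a logarithmic inequality.

\begin{corollary}[Logarithmic Sobolev inequality]\label{cor:LogSob}
Let $u=\sum u_{a,b}$ be an even finite sum with $\|u\|_2=1$. With $j,k$ as in \eqref{eq:EigVal},
\begin{equation*}
 \int_X|u|^2\log|u|^2\leq m\sum_{a,b}\Big(\sum_{i=0}^{j-1}\frac{1}{\frac m2+i}+\sum_{i=0}^{k-1}\frac{1}{\frac12+i}\Big)\|u_{a,b}\|_2^2,
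\end{equation*}
and the factor $m$ cannot be lowered.
\end{corollary}

\begin{proof}
The inequality $\langle\mathcal A_su,u\rangle\leq\|u\|_p^2$ is an equality at $s=0$. We differentiate it there; the right hand side has the derivative $-\frac1m\int|u|^2\log|u|^2$. For sharpness take $u\propto1+\epsilon Y$ with a real harmonic $Y$ of bidegree $(1,1)$. Both sides are then $2\epsilon^2\|Y\|_2^2+o(\epsilon^2)$.
\end{proof}

Finally, Theorem B contains the split counterpart of the inequalities on complex and quaternionic spheres in \cite{FL12,CLZ14}. Let $\mathbb F=\mathbb C$ or $\mathbb H$, let $n\geq2$, and identify $\R^{m+1}$ with $\mathbb F^n$. The quotient of $X$ by the unit scalars of $\mathbb F$ is the space of isotropic lines of $U(n,n)$ or $Sp(n,n)$. Put $\Delta_{\mathbb F}:=\xi_1^*\xi_2-\zeta_1^*\zeta_2\in\mathbb F$.

\begin{corollary}\label{cor:Unitary}
Let $0<\lambda<\dim_\R\mathbb F$. If $\phi_1,\phi_2\in L^p(X)$ are invariant under the unit scalars, then
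\begin{equation*}
 \Big|\iint\phi_1\overline{\phi_2}\,|\Delta_{\mathbb F}|^{-\lambda}\Big|\leq\|\phi_1\|_p\|\phi_2\|_p\iint|\Delta_{\mathbb F}|^{-\lambda},
\end{equation*}
with equality for constant functions.
\end{corollary}

\begin{proof}
We may assume that the $\phi_i$ are smooth. We have $\Delta=\Re\Delta_{\mathbb F}$. For $\lambda<1$ the average of $|\Re(c\,\Delta_{\mathbb F})|^{-\lambda}$ over the unit scalars $c$ is a constant multiple of $|\Delta_{\mathbb F}|^{-\lambda}$. Hence \eqref{eq:KnappStein} holds for invariant functions with $\Delta_{\mathbb F}$ in place of $\Delta$. Since $n\geq2$, the distribution of $\xi_1^*\xi_2$ has a bounded density on $\mathbb F$, and so has that of $\Delta_{\mathbb F}$. The new integrals therefore converge and are analytic for $\lambda<\dim_\R\mathbb F<m$, and the identity persists in this range. Now apply Theorem B.
\end{proof}

\addcontentsline{toc}{section}{References}
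\begin{thebibliography}{99}

\bibitem{Bar98} F.~Barthe, \emph{Optimal Young's inequality and its converse: a simple proof}, Geom. Funct. Anal. \textbf{8} (1998), 234--242.

\bibitem{Bec75} W.~Beckner, \emph{Inequalities in Fourier analysis}, Ann. of Math. \textbf{102} (1975), 159--182.

\bibitem{Bec93} W.~Beckner, \emph{Sharp Sobolev inequalities on the sphere and the Moser--Trudinger inequality}, Ann. of Math. \textbf{138} (1993), 213--242.

\bibitem{BK80} M.~Berger and J.~L. Kazdan, \emph{A Sturm--Liouville inequality with applications to an isoperimetric inequality for volume in terms of injectivity radius, and to wiedersehen manifolds}, General Inequalities 2, Birkh\"auser, 1980, 367--377.

\bibitem{BOO96} T.~Branson, G.~\'Olafsson and B.~{\O}rsted, \emph{Spectrum generating operators and intertwining operators for representations induced from a maximal parabolic subgroup}, J. Funct. Anal. \textbf{135} (1996), 163--205.

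\bibitem{CLZ14} M.~Christ, H.~Liu and A.~Zhang, \emph{Sharp Hardy--Littlewood--Sobolev inequalities on quaternionic Heisenberg groups}, arXiv:1407.3417.

\bibitem{DZ15} J.~Dou and M.~Zhu, \emph{Reversed Hardy--Littlewood--Sobolev inequality}, Int. Math. Res. Not. (2015), 9696--9726.

\bibitem{Dro14} A.~Drouot, \emph{Sharp constant for a $k$-plane transform inequality}, Anal. PDE \textbf{7} (2014), 1237--1252.

\bibitem{Flo16} T.~C. Flock, \emph{Uniqueness of extremizers for an endpoint inequality of the $k$-plane transform}, J. Geom. Anal. \textbf{26} (2016), 570--602.

\bibitem{Fos07} D.~Foschi, \emph{Maximizers for the Strichartz inequality}, J. Eur. Math. Soc. \textbf{9} (2007), 739--774.

\bibitem{FL12} R.~L. Frank and E.~H. Lieb, \emph{Sharp constants in several inequalities on the Heisenberg group}, Ann. of Math. \textbf{176} (2012), 349--381.

\bibitem{HKMM11} J.~Hilgert, T.~Kobayashi, G.~Mano and J.~M\"ollers, \emph{Special functions associated to a certain fourth order differential equation}, Ramanujan J. \textbf{26} (2011), 1--34.

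\bibitem{Joh38} F.~John, \emph{The ultrahyperbolic differential equation with four independent variables}, Duke Math. J. \textbf{4} (1938), 300--322.

\bibitem{KM11} T.~Kobayashi and G.~Mano, \emph{The Schr\"odinger model for the minimal representation of the indefinite orthogonal group $O(p,q)$}, Mem. Amer. Math. Soc. \textbf{213} (2011), no.~1000; arXiv:0712.1769.

\bibitem{KO03a} T.~Kobayashi and B.~{\O}rsted, \emph{Analysis on the minimal representation of $O(p,q)$. I. Realization via conformal geometry}, Adv. Math. \textbf{180} (2003), 486--512.

\bibitem{KO03b} T.~Kobayashi and B.~{\O}rsted, \emph{Analysis on the minimal representation of $O(p,q)$. III. Ultrahyperbolic equations on $\R^{p-1,q-1}$}, Adv. Math. \textbf{180} (2003), 551--595.

\bibitem{LS21} E.~Lenzmann and J.~Sok, \emph{A sharp rearrangement principle in Fourier space and symmetry results for PDEs with arbitrary order}, Int. Math. Res. Not. (2021), 15040--15081.

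\bibitem{Lie83} E.~H. Lieb, \emph{Sharp constants in the Hardy--Littlewood--Sobolev and related inequalities}, Ann. of Math. \textbf{118} (1983), 349--374.

\bibitem{Lie90} E.~H. Lieb, \emph{Gaussian kernels have only Gaussian maximizers}, Invent. Math. \textbf{102} (1990), 179--208.

\bibitem{NOT22} G.~Negro, D.~Oliveira e Silva and C.~Thiele, \emph{When does $e^{-|\tau|}$ maximize Fourier extension for a conic section?}, arXiv:2209.03916.

\bibitem{Ors12} B.~{\O}rsted, \emph{Analysis on flag manifolds and Sobolev inequalities}, arXiv:1207.6302.

\bibitem{Ors26} B.~{\O}rsted, \emph{Conformal symmetries in geometry and harmonic analysis}, arXiv:2603.11036.

\bibitem{PW52} E.~M. Patterson and A.~G. Walker, \emph{Riemann extensions}, Quart. J. Math. Oxford \textbf{3} (1952), 19--28.

\bibitem{SW71} E.~M. Stein and G.~Weiss, \emph{Introduction to Fourier analysis on Euclidean spaces}, Princeton University Press, 1971.

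\bibitem{Str77} R.~S. Strichartz, \emph{Restrictions of Fourier transforms to quadratic surfaces and decay of solutions of wave equations}, Duke Math. J. \textbf{44} (1977), 705--714.

\end{thebibliography}

\end{document}
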